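\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\setlist[enumerate]{label=(\roman*), leftmargin=*, itemsep=2pt}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\alt}{\mathrm{alt}}
\newcommand{\defn}[1]{{\bfseries\itshape #1}}
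\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Bethe equations of reductive groups]{Reality and positivity for the Bethe equations of an arbitrary reductive group and representation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Nekrasov and Shatashvili attached a system of Bethe equations of XXX type to a complex reductive group $G$ and a collection of representations of $G$ with masses. For products of general linear groups along a chain, these are the equations of the Heisenberg magnet and of the discrete Wronski map. For most groups and representations no underlying spin chain is known. We prove for every $G$ and all representations that if the twist is unitary and the masses lie symmetrically in the strip $|\Im m|\le\frac12$, then each isolated solution is simple, lies in the same Weyl group orbit as its complex conjugate, and has positive Gaudin norm. This extends the self-conjugacy theorem of Vladimirov, and the discrete Shapiro--Shapiro theorem of Mukhin, Tarasov, and Varchenko in its Bethe ansatz form. We construct Bethe vectors in a finite-dimensional Hilbert space directly from the equations, and prove that they are orthogonal and satisfy Gaudin's norm formula. The main step is to show that the antisymmetrization of an explicit indefinite kernel is positive semidefinite, which we do using $\fsl_2$-triples and the cohomology of toric varieties.
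\end{abstract}

\maketitle

\section{Introduction}\label{sec_intro}

\noindent The \defn{discrete Wronskian} with step $i=\sqrt{-1}$ of entire functions $f_1,\dots,f_N$ is
$$
\det\big(f_l(u+\tfrac{i}{2}(N+1-2j))\big)_{1\le j,l\le N}.
$$
If each $f_l$ is a quasi-exponential, that is, $e^{h_lu}$ times a polynomial, then this determinant equals $e^{(h_1+\cdots+h_N)u}P(u)$ for a polynomial $P$. Mukhin, Tarasov, and Varchenko proved the following.

\begin{thm}[Reality theorem for discrete Wronskians \cite{MTV12}]\label{thm_MTV}
Suppose that $h_1,\dots,h_N$ are real, that $P\neq0$ has real coefficients, and that the zeros of $P$ lie in the strip $|\Im u|\le\frac12$. Then the span of $f_1,\dots,f_N$ has a basis of real quasi-exponentials.\hfill\qed
\end{thm}

This generalizes the reality theorems for ordinary Wronskians of polynomials (the Shapiro--Shapiro conjecture) and of quasi-exponentials \cite{MTV09a,MTV09b}, which were later strengthened to positivity theorems in \cite{KP,KMT}. In all of these papers, the spaces of functions are matched with eigenvectors of a quantum integrable model, and the conclusion comes from a positive Hermitian form supplied by representation theory. (The Shapiro--Shapiro conjecture itself also has a topological proof \cite{LP}.)

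The link with integrable models is the Bethe ansatz. Let $N=2$, write $P(u)=\prod_a(u+m_a)$, and let $t_1,\dots,t_n$ be the zeros of $f_1$. Evaluating the discrete Wronskian at $t_j\pm\frac i2$ gives, generically,
\begin{align}\label{heisenberg}
\prod_a\frac{t_j+m_a+\frac i2}{t_j+m_a-\frac i2}=e^{i(h_1-h_2)}\prod_{l\neq j}\frac{t_j-t_l+i}{t_j-t_l-i}\quad\text{ for }1\le j\le n.
\end{align}
These are the Bethe equations of the Heisenberg XXX chain. The $t_j$ are often not real, but the set $\{t_1,\dots,t_n\}$ is stable under complex conjugation. This phenomenon goes back to Vladimirov \cite{Vla}, and it is usually regarded as a consequence of the self-adjointness of the chain, rather than of the equations alone (see, e.g., the discussion in \cite{ABG}).

In this paper we show that it holds for every reductive group and every representation, whether or not there is a spin chain behind the equations.

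Let $G$ be a connected complex reductive group, with maximal torus $T$, Weyl group $W$, roots $R\supseteq R_+$, and cocharacter lattice $\Lambda$. Set $\ft_\R:=\Lambda\otimes\R$ and $\ft:=\Lambda\otimes\C$, so that $\bar t$ and $\Im t$ are defined for $t\in\ft$. Fix finitely many triples $(N_a,k_a,m_a)$, where $N_a$ is a finite-dimensional representation of $G$, $k_a$ is a positive integer (twice the spin), and $m_a\in\C$ is a \defn{mass}. A \defn{twist} is a homomorphism $q:\Lambda\to\C^\times$ which is trivial on the coroots; it is \defn{unitary} if $|q|=1$. The \defn{Bethe equations} for $t\in\ft$ are
\begin{align}\label{bethe}
\prod_a\prod_{\chi\in N_a}\left(\frac{\chi(t)+m_a+\frac{ik_a}2}{\chi(t)+m_a-\frac{ik_a}2}\right)^{\chi(\lambda)}=q(\lambda)\prod_{\alpha\in R_+}\left(\frac{\alpha(t)+i}{\alpha(t)-i}\right)^{\alpha(\lambda)}\quad\text{ for all }\lambda\in\Lambda,
\end{align}
where $\chi\in N_a$ runs over the nonzero weights of $N_a$, with multiplicity. They are the vacuum equations of the gauge theories studied by Nekrasov and Shatashvili \cite{NS}. Taking $G=\GL_n$, $N_a=\C^n$, and $k_a=1$ gives \eqref{heisenberg}.

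As usual, a \defn{solution} is required to lie in the open set $\ft^\circ$ where no root vanishes and no numerator or denominator in \eqref{bethe} vanishes. Up to a factor $-i$, the logarithmic Jacobian of \eqref{bethe} is the \defn{Gaudin matrix}
$$
H(t):=\sum_a\sum_{\chi\in N_a}\frac{k_a\,\chi\otimes\chi}{(\chi(t)+m_a)^2+\frac{k_a^2}4}-\sum_{\alpha\in R_+}\frac{2\,\alpha\otimes\alpha}{\alpha(t)^2+1},
$$
written in a basis of $\Lambda$. The \defn{Gaudin norm} is
$$
\cN(t):=\det H(t)\prod_{\alpha\in R_+}\frac{\alpha(t)^2+1}{\alpha(t)^2}.
$$
In the next three theorems we impose the analogue of the hypothesis of Theorem~\ref{thm_MTV}:
\begin{align}\label{strip}
\text{the multiset $\{(N_a,k_a,m_a)\}$ is stable under $m_a\mapsto\bar m_a$, and $|\Im m_a|\le\tfrac12$ for all $a$.}
\end{align}

\begin{thm}[Reality theorem for reductive groups]\label{thm_main}
Let $t$ be an isolated solution of \eqref{bethe} with a unitary twist.
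\begin{enumerate}
\item We have $\bar t\in Wt$. Equivalently, every real $W$-invariant polynomial is real at $t$.
\item We have $\cN(t)>0$. In particular, $t$ is a simple solution.
\end{enumerate}
\end{thm}

\begin{example}\label{eg_intro}
Let $G=\GL_2$, take the single triple $(\C^2,k,0)$ with $k\ge2$, and let $q=-1$ on the standard basis of $\Lambda$. Then $t=(\tau,-\tau)$ is a solution when $\tau^2=-k/4$. It is not real, but $\bar t=(-\tau,\tau)\in Wt$, and we calculate that
$$
\cN(t)=\frac{32}{k(k-1)}>0.
$$
The same formula shows that Theorem~\ref{thm_main} would fail if $k$ were allowed to be any positive real number.
\end{example}

The theorem also fails for nonisolated solutions and for any wider strip (see Example~\ref{eg_sharp}). When $G$ is a torus and the masses are real, it follows from an elementary convexity argument. The difficulty in general is that the roots enter $H$ with the opposite sign to the weights.

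We deduce Theorem~\ref{thm_main} by constructing the Bethe vectors that an integrable model would provide. For the Heisenberg chain, the norm formula below is that of Gaudin and Korepin \cite{Kor}.

\begin{thm}[Bethe vectors for reductive groups]\label{thm_vectors}
There is a finite-dimensional Hilbert space $\mathcal H$ and a $W$-invariant regular map $\psi:\ft^\circ\to\mathcal H$, independent of the twist, with the following properties.
\begin{enumerate}
\item If $t$ is an isolated solution of \eqref{bethe}, then $\psi(t)\neq0$.
\item If $t$ and $t'$ are solutions with the same unitary twist, then
$$
\langle\psi(t),\psi(t')\rangle=\begin{cases}\cN(t)&\text{if }\bar t'\in Wt,\\0&\text{otherwise.}\end{cases}
$$
\end{enumerate}
\end{thm}

The construction also constrains the solutions when the twist is not unitary.

\begin{thm}[Half-plane theorem]\label{thm_half}
Let $q$ be any twist, and let $\theta$ be the linear form on $\ft_\R$ extending $\log|q|$. Then $\theta(\Im t)\ge0$ for every isolated solution $t$ of \eqref{bethe}.
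\end{thm}

We prove all three theorems in a slightly more general setting, in which the simple factors of $G$ may have different steps. It includes the XXX Bethe equations of every simple Lie algebra (see Section~\ref{sec_examples}). We do not construct commuting Hamiltonians on $\mathcal H$, and we make no claim about the completeness of the Bethe vectors.

The proof first treats the roots as if they were weights of negative spin. The resulting abelian problem has an explicit kernel, given by a sum over the vertices of a periodic hyperplane arrangement. This kernel vanishes on pairs of distinct solutions and restricts to $\det H$ on the diagonal, but it is indefinite. Our main technical result is that the contribution of each vertex becomes positive semidefinite after antisymmetrization (Theorem~\ref{thm_positive}). We argue by induction on the rank. The inductive hypothesis gives a Lyapunov inequality for a certain multiplication operator, and it remains to show that its eigenvalues lie in the lower half-plane. This is where we use that the weights come from representations of $G$ and that the $k_a$ are integers.

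Several ingredients have antecedents. Varchenko \cite{Var} developed the Bethe ansatz of Gaudin type for arbitrary weighted hyperplane arrangements, including the treatment of degenerate isolated solutions through their local algebras. The products in our kernel have the form of hypertoric stable envelopes (cf.\ \cite[Section 4.1]{AO}). Our Bethe vectors are modeled on the wave functions of the Bose gas for a root system \cite{EOS}, in whose attractive regime $\fsl_2$-triples already appear \cite{HO}. Finally, we use Martin's comparison \cite{Mar} of the moment maps of a group and of its maximal torus.

\subsection*{Outline}
Section~\ref{sec_background} sets up the general equations and states the results we quote. In Section~\ref{sec_kernel} we define the kernel and prove a recursion for it. Section~\ref{sec_vanishing} contains the vanishing theorem which locates the eigenvalues, and Section~\ref{sec_positive} derives positive semidefiniteness from it. We construct the Bethe vectors and prove Theorems~\ref{thm_main}, \ref{thm_vectors}, and~\ref{thm_half} in Section~\ref{sec_vectors}. Section~\ref{sec_examples} discusses special cases.

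\section{Background}\label{sec_background}

\noindent Here we fix notation, rewrite the Bethe equations in the form used in the proofs, and collect facts about zonotopal algebra, toric varieties, $\fsl_2$-triples, and complete intersections.

\subsection{Notation}
Let $r:=\dim\ft$. For a rational function $f$ on $\ft$, we set
$$
f^*(t):=\overline{f(\bar t)}\qquad\text{and}\qquad[f](t,u):=f(t)f^*(u).
$$
A polynomial on $\ft\times\ft$ is \defn{positive semidefinite} if it is a finite sum of terms $[f]$ with $f\in\C[\ft]$. We write
$$
\delta:=-i(t-u)\in\ft,\qquad\Alt f(t):=\frac1{|W|}\sum_{w\in W}\sgn(w)f(wt).
$$
Cohomology has complex coefficients, and $T^c$ is the maximal compact subgroup of $T$.

\subsection{Bethe data}\label{sec_data}
A \defn{Bethe datum} consists of a group $G$ as above; a positive real number, called the \defn{step}, for each simple factor of its Lie algebra $\fg$; a finite set $A$ with an involution $a\mapsto a'$, possibly with fixed points; and for each $a\in A$, a representation $N_a$, a positive integer $k_a$, and real numbers $z_a$, $s_a>0$, and $d_a>0$. We require that $N_a$, $k_a$, $z_a$, and $d_a$ are unchanged under $a\mapsto a'$, and that
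\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} $s_a+s_{a'}=k_ad_a$ and $|s_a-s_{a'}|<d_a$;
\item\label{D2} every simple factor acting nontrivially on $N_a$ has step $d_a$ or $k_ad_a$.
\end{enumerate}
We let $d_\alpha$ denote the step of the factor containing the root $\alpha$. If $G'\subseteq G$ is a connected reductive subgroup containing $T$, then any $G'$-subrepresentations $N_a'\subseteq N_a$ with $N'_a=N'_{a'}$ define a Bethe datum for $G'$.

The \defn{list} $X$ of the datum is the family of triples $(v_j,z_j,s_j)$ consisting of
$$
(\chi,z_a,s_a)\ \text{ for $a\in A$ and $\chi\in N_a$},\qquad\text{and}\qquad(\alpha,0,-d_\alpha)\ \text{ for }\alpha\in R_+.
$$
For $j\in X$ and $\lambda\in\Lambda$, we define
$$
\ell_j:=v_j+z_j,\qquad p_j^\pm:=\pm\ell_j+is_j,\qquad b_j:=\frac{\ell_j+is_j}{\ell_j-is_j},\qquad B^\lambda:=\prod_{j\in X}b_j^{v_j(\lambda)}.
$$
The multiset $\cM$ of all the affine-linear functions $p_j^\pm$ is $W$-invariant. Let $\ft^\circ$ be the set where no root and no element of $\cM$ vanishes. For a twist $q$, the \defn{Bethe scheme} $S_q\subseteq\ft^\circ$ is defined by $B^\lambda=q(\lambda)$ for all $\lambda\in\Lambda$. It is $W$-stable, and since $(B^\lambda)^*=B^{-\lambda}$, complex conjugation takes $S_q$ to $S_{1/\bar q}$. Finally, we set
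\begin{align}\label{general_H}
H:=\sum_{j\in X}\frac{2s_j}{\ell_j^2+s_j^2}\,v_j\otimes v_j,\qquad\cN:=\det H\prod_{\alpha\in R_+}\frac{\alpha^2+d_\alpha^2}{\alpha^2},
\end{align}
so that $d\log B^\lambda=-iH(\lambda,\cdot)$.

Under the hypothesis \eqref{strip}, the equations \eqref{bethe} come from a Bethe datum in which all steps and all $d_a$ equal $1$. A triple with real mass gives a fixed point of the involution, with $z_a=m_a$ and $s_a=k_a/2$. For a pair of triples with masses $z\pm iy$, regrouping the linear factors gives two elements of $A$ with the same real mass $z$ and with $s=k/2\pm y$. If $0<y<\frac12$, we let the involution exchange them. If $y=\frac12$, we let it fix them, replace $k$ by $k\pm1$, and discard the element with $s=0$ if there is one. This changes neither $H$ nor $\cN$, and can only enlarge $\ft^\circ$. From now on we work with an arbitrary Bethe datum.

\subsection{Zonotopal algebra}
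Let $Y\subseteq X$ be a sublist. The words \emph{rank}, \emph{independent}, and \emph{basis} refer to the vectors $v_j$ for $j\in Y$, and we say that $Y$ \defn{spans} if it has rank $r$. For $\lambda\in\ft_\R$, let $Y_\lambda:=\{j\in Y:v_j(\lambda)=0\}$. If $Y$ spans, a \defn{ray} of $Y$ is a primitive vector $\rho\in\Lambda$ such that $Y_\rho$ has rank $r-1$. The rays generate the cones of the fan cut out by the hyperplanes $v_j=0$. Hence:
\begin{equation}\label{ray_property}
\parbox{0.85\textwidth}{if a linear form is negative at $\lambda\in\ft_\R$, then it is negative at some ray $\rho$ such that every $\pm v_j$ which is nonnegative at $\lambda$ is nonnegative at $\rho$.}
\end{equation}

\begin{thm}[{\cite{DR}; see \cite[Section 3]{HR}}]\label{thm_zonotopal}
Suppose that $X$ spans. Let $\cP\subseteq\C[\ft]$ be the span of the products $\prod_{j\notin Y}v_j$ over all spanning sublists $Y$. Then $\dim\cP$ is the number of bases of $X$, and $\cP$ is a linear complement to the ideal generated by the products $\prod_{j\notin X_\rho}v_j$ over all rays $\rho$.\hfill\qed
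\end{thm}

\subsection{Toric varieties}
Let $U=\C^n$ be a representation of $T$ with weights $u_1,\dots,u_n$, and let $\eta\in\ft_\R^*$ be rational and outside the span of any $r-1$ of them. The level set
$$
Z:=\Big\{\omega\in U:\sum_j|\omega_j|^2u_j=\eta\Big\}
$$
of the moment map is a manifold (possibly empty), and its tangent space at $\omega$ together with $\ft_\R\cdot\omega$ spans $U$ over $\R$. The group $T^c$ acts with finite stabilizers, and $Z/T^c$ is a semi-projective toric orbifold. Let $Z_0\subseteq Z$ be the common zero set of the $T$-invariant polynomials on $U$ with no constant term. Then $Z_0/T^c$ is called the \defn{core}.

\begin{thm}[{\cite[Corollary 2.12 and Section 3]{HS}}]\label{thm_toric}~
\begin{enumerate}
\item The kernel of $H^*_T(\mathrm{pt})\to H^*_{T^c}(Z)$ is generated by the products $\prod_{j\in L}u_j$, over all subsets $L$ such that $\eta$ is not in the cone generated by $\{u_j:j\notin L\}$.
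\item The set $Z_0$ is compact, and $H^*_{T^c}(Z)\to H^*_{T^c}(Z_0)$ is an isomorphism.\hfill\qed
\end{enumerate}
\end{thm}

We also use two standard facts. First, if a $T^c$-space admits a nowhere zero equivariant map to a representation, then the product of the weights of that representation vanishes in its equivariant cohomology. Second, let $G_0\supseteq T$ be connected reductive with Weyl group $W_0$, and let $\Omega$ be a $G_0$-variety. Then $H_T^*(\Omega)=H_T^*(\mathrm{pt})\otimes_{H^*_{G_0}(\mathrm{pt})}H^*_{G_0}(\Omega)$, and $H^*_T(\mathrm{pt})$ is free over $H^*_{G_0}(\mathrm{pt})=H^*_T(\mathrm{pt})^{W_0}$ \cite[Section 1]{Bri}. Therefore
\begin{align}\label{invariant_generators}
\text{the kernel of $H^*_T(\mathrm{pt})\to H^*_T(\Omega)$ is generated by $W_0$-invariant elements.}
\end{align}

\subsection{\texorpdfstring{$\fsl_2$}{sl2}-triples}
The graded Jacobson--Morozov theorem states that if $t\in\ft$, and an element $e$ of a simple factor of $\fg$ satisfies $[t,e]=ce$ with $c\neq0$, then $e$ is the raising element of an $\fsl_2$-triple in that factor whose neutral element commutes with $t$ (see \cite[Section 2]{KL}). We allow the zero triple.

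\begin{lem}\label{lem_sl2}
Suppose that two commuting $\fsl_2$-triples, with raising elements $e',e''$ and neutral elements $h',h''$, act on a finite-dimensional space. Then for all $k\ge1$, the kernel of $(e')^k\pm e''$ lies in the sum of the eigenspaces of $h'+kh''$ with eigenvalue at least $1-k$.
\end{lem}

\begin{proof}
We may assume that the space is a tensor product $L'\otimes L''$ of irreducible modules, where $L'$ has highest weight $n$. Split the weight basis of $L'$ into Jordan chains for $(e')^k$. The weights in a chain $C$ run from $-n+2\nu$ to $n-2\nu'$ in steps of $2k$, where $0\le\nu,\nu'\le k-1$. So on $C$ we have $h'=\nu-\nu'+k\tilde h$, where $\tilde h$ is the neutral element of an $\fsl_2$-action with raising element $(e')^k$. On $C\otimes L''$, the operator $(e')^k\pm e''$ is the raising element of an $\fsl_2$-action with neutral element $\tilde h+h''$. Its kernel therefore lies where $\tilde h+h''\ge0$, and there $h'+kh''\ge\nu-\nu'\ge1-k$.
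\end{proof}

\subsection{Complete intersections}
Let $\cO$ be the local algebra of an isolated common zero of $r$ functions of $r$ complex variables, and let $\mathrm{ev}:\cO\to\C$ be evaluation at that zero. By \cite{SS}, the Jacobian determinant of the functions is nonzero in $\cO$, and there is a linear functional $\tau$ on $\cO$ such that the pairing $\tau(xy)$ is nondegenerate.

\begin{lem}\label{lem_socle}
Suppose that $\cK\in\cO\otimes\cO$ is annihilated by $x\otimes1-1\otimes x$ for all $x\in\cO$, and that $(\mathrm{ev}\otimes1)\cK=0$. Then the image of $\cK$ under multiplication $\cO\otimes\cO\to\cO$ is zero.
\end{lem}

\begin{proof}
The map $x\mapsto(\tau(x\,\cdot)\otimes1)\cK$ is $\cO$-linear, so it is multiplication by some $c\in\cO$. Thus $\cK=\sum_lx^l\otimes cx_l$, where $(x_l)$ and $(x^l)$ are dual bases. Write $\mathrm{ev}=\tau(y\,\cdot)$ with $y\neq0$. Then $cy=0$, so $c$ is nilpotent. For every $x$, the number $\tau(xc\sum_lx^lx_l)$ is the trace of multiplication by $xc$, which is zero. Hence $c\sum_lx^lx_l=0$.
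\end{proof}

\section{The kernel of a list}\label{sec_kernel}

\noindent We now attach a polynomial $K_Y(t,u)$ to every sublist $Y\subseteq X$, and prove a recursion for it which is used throughout the paper.

For an independent sublist $J$, let $\vol(J)$ be the index of the lattice generated by $\{v_j:j\in J\}$ in the lattice of all characters of $T$ in its span. Choose generic real numbers $(c_j)_{j\in Y}$. If $J$ is a basis of $Y$ and $l\in Y\setminus J$, then $v_l-c_l$ is a nonzero constant on $\{\xi\in\ft_\R:v_j(\xi)=c_j\text{ for all }j\in J\}$. Let $\sigma_l(J)$ be its sign, and define
\begin{align}\label{defn_K}
K_Y:=\sum_{J\text{ basis of }Y}\vol(J)\prod_{j\in J}2s_j\prod_{l\in Y\setminus J}\big[p_l^{\sigma_l(J)}\big].
\end{align}
In particular $K_\emptyset=1$. If $Y$ does not span, then $K_Y$ is pulled back from the quotient of $\ft$ by the common kernel of the $v_j$, on which $Y$ does span. For $\lambda\in\ft_\R$, we also define
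$$
P^Y_\lambda:=\prod_{j\in Y\setminus Y_\lambda}p_j^{\sgn v_j(\lambda)},\qquad P_\lambda:=P_\lambda^X.
$$

\begin{prop}\label{prop_flux}
The polynomial $K_Y$ does not depend on $(c_j)$. If $Y$ is nonempty and spans, then
\begin{align}\label{flux}
K_Y\cdot\delta=\sum_{\rho\text{ ray of }Y}[P^Y_\rho]\,K_{Y_\rho}\cdot\rho
\end{align}
as $\ft$-valued polynomials in $(t,u)$.
\end{prop}

\begin{proof}
We prove \eqref{flux} using the same $(c_j)$ on both sides. Independence of $(c_j)$ then follows by induction on the rank.

The hyperplanes $v_j=c_j$ form a simple arrangement in $\ft_\R$, whose vertices correspond to the bases of $Y$. Give each vertex or edge $F$ the weight $\mathrm{wt}(F)$ equal to the product over $j\in Y$ of $[p_j^+]$, $2s_j$, or $[p_j^-]$, according as $v_j-c_j$ is positive, zero, or negative on $F$. To an oriented edge $F$ with primitive direction $\rho$, lying on the hyperplanes indexed by $J'$, assign the vector $\mathrm{wt}(F)\vol(J')\rho$.

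Consider the vertex $\xi$ with basis $J$, and let $(\omega_j)_{j\in J}$ be the dual basis of $\ft_\R$. The edges leaving $\xi$ have directions $\pm\omega_j$, and for them $\vol(J\setminus\{j\})\rho=\pm\vol(J)\omega_j$. A direct calculation gives
$$
[p_j^+]-[p_j^-]=2s_j\,v_j(\delta).
$$
So the vectors of the edges leaving $\xi$ add up to
$$
\vol(J)\,\mathrm{wt}(\xi)\sum_{j\in J}v_j(\delta)\omega_j=\vol(J)\,\mathrm{wt}(\xi)\,\delta.
$$
Summing over all vertices gives the left-hand side of \eqref{flux}. In this sum the bounded edges cancel, since each occurs with both orientations. The unbounded edges with direction $\rho$ correspond to the bases of $Y_\rho$, and together they contribute $[P_\rho^Y]K_{Y_\rho}\rho$.
\end{proof}

\begin{cor}\label{cor_kernel}~
\begin{enumerate}
\item We have $K_X(wt,wu)=K_X(t,u)$ for all $w\in W$.
\item We can write $K_Y$ as a finite sum of terms $[P_\lambda^Y]\,C(t-u)$, where $C$ is a rational function and $\lambda\in\ft_\R$ satisfies $Y_\lambda=\emptyset$.
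\end{enumerate}
\end{cor}

\begin{proof}
The sum \eqref{defn_K} is unchanged if we negate $v_j$, $z_j$, and $c_j$ for some $j$. Since $W$ permutes $X$ up to such sign changes, part (i) follows from the independence of $(c_j)$.

For part (ii), apply a nonzero linear form to \eqref{flux}, solve for $K_Y$, and use induction on the rank. This works because $P^Y_\rho P^{Y_\rho}_\lambda=P^Y_{\rho+\epsilon\lambda}$ for small $\epsilon>0$.
\end{proof}

The terms of $K_X$ have both signs, since $s_j<0$ for the roots. We let $K^\alt_X$ denote the result of applying $\Alt$ to $K_X$ in both variables, and we set
$$
E:=\operatorname{span}\{K_X^\alt(\cdot,u):u\in\ft\}\subseteq\C[\ft].
$$
By Corollary~\ref{cor_kernel}(i), it is enough to antisymmetrize in $u$. Hence $E$ lies in the span of the polynomials $K_X(\cdot,u)$. If $X$ spans, then expanding the products in \eqref{defn_K} shows that $E\subseteq\cP$.

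\begin{example}\label{eg_kernel}
In Example~\ref{eg_intro}, the list consists of $t_1$ and $t_2$ with $s=k/2$, and $\alpha=t_1-t_2$ with $s=-1$. Whatever the signs $\sigma_l(J)$ are, the three bases contribute $k^2[\alpha]$, $-2k[\alpha/2]$, and $-2k[\alpha/2]$ to $K_X^\alt$. Thus $K_X^\alt=k(k-1)[\alpha]$.
\end{example}

\section{A vanishing theorem}\label{sec_vanishing}

\noindent In this section we embed $E$ into a finite-dimensional quotient of $\C[\ft]$, and show that its image is supported in an open half-space (see Theorem~\ref{thm_vanishing}). We assume that $X$ spans, and that we are given a nonzero $W$-invariant linear form $\theta\in\ft_\R^*$.

Fix a maximal compact subgroup $G^c\supseteq T^c$ of $G$, and an invariant inner product on $i\operatorname{Lie}(G^c)\supseteq\ft_\R$. We extend linear forms on $\ft_\R$ by zero on the orthogonal complement. Then $\theta$ is $G^c$-invariant. Choose a rational $\eta\in\ft_\R^*$ such that for every ray $\rho$ of $X$,
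\begin{align}\label{eta}
\eta(\rho)\neq0,\qquad\text{and}\qquad|\eta-\theta|\,|\rho|<|\theta(\rho)|\ \text{ whenever }\theta(\rho)\neq0.
\end{align}
Let $I\subseteq\C[\ft]$ be the ideal generated by the $P_\rho$, over all rays $\rho$ with $\eta(\rho)>0$.

\begin{lem}\label{lem_complement}
We have $\C[\ft]=\cP\oplus I$.
\end{lem}

\begin{proof}
Regard the constants $z=(z_j)_{j\in X}$ as indeterminates, and let $M$ be the corresponding quotient of $\C[z][\ft]$. Up to sign, the top-degree part of $P_\rho$ is $\prod_{j\notin X_\rho}v_j$, and $\eta$ is positive on one of $\pm\rho$. So by Theorem~\ref{thm_zonotopal} and induction on the degree, the map $\C[z]\otimes\cP\to M$ is surjective.

For a basis $J$ of $X$, choose signs $(\sigma_j)_{j\in J}$ so that $\eta$ is a positive combination of the $\sigma_jv_j$, and let $t_J$ be the common zero of the $p_j^{\sigma_j}$. If $\eta(\rho)>0$, then $\sigma_jv_j(\rho)>0$ for some $j\in J$, so $P_\rho(t_J)=0$. For generic $z$ the points $t_J$ are distinct, so the fiber of $M$ has dimension at least $\dim\cP$. Hence every element of the kernel of $\C[z]\otimes\cP\to M$ vanishes for generic $z$, and the map is an isomorphism. Now specialize $z$.
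\end{proof}

\begin{thm}\label{thm_vanishing}
Let $t_0\in\ft$ satisfy $\theta(\Im t_0)\ge0$. Then every $f\in E$ maps to zero in the localization of $\C[\ft]/I$ at $t_0$.
\end{thm}

We fix such a point $t_0$ for the rest of the section. The idea is to interpret the localization as the cohomology of a toric variety, and to write $f$ as a product of two classes. One class vanishes where a certain function $\Phi$ is nonzero, and the other vanishes near the critical points of $\Phi$.

\subsection{The function \texorpdfstring{$\Phi$}{Phi}}
Let $G_0$ be the centralizer of $t_0$. It is a connected reductive group with roots $R_0=\{\alpha:\alpha(t_0)=0\}$ and maximal compact subgroup $G_0^c:=G_0\cap G^c$. Let $W_0$ be its Weyl group, and set $\Delta_0:=\prod_{\alpha\in R_0\cap R_+}\alpha$. We identify $H_T^*(\mathrm{pt})$ with $\C[\ft]$ by sending a weight $v$ to the function $v(t-t_0)$. This identification is $W_0$-equivariant.

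Let $U$ be the representation of $G_0$ whose points are the tuples $\omega=(e,(x_a)_{a\in A},(y_a)_{a\in A})$ such that:
\begin{itemize}
\item $e\in\fg$ is a sum of root vectors for roots $\alpha\in R$ with $\alpha(t_0)=id_\alpha$;
\item $x_a\in N_a$ satisfies $t_0\cdot x_a=(-z_a-is_a)x_a$;
\item $y_a\in N_a^*$ satisfies $t_0\cdot y_a=(z_a-is_a)y_a$.
\end{itemize}
Under our identification, the weights of $U$ are exactly the elements of $\cM$ which vanish at $t_0$. Writing $U^{\lambda>0}$ for the sum of the weight spaces positive at $\lambda$, and so on, we conclude that
\begin{align}\label{local_P}
\text{$P_\lambda$ is the product of the weights of $U^{\lambda>0}$ times a polynomial which is nonzero at $t_0$.}
\end{align}

For $a\in A$, let $e'$ be the sum of the components of $e$ in the simple factors of step $d_a$. Let $e''$ be the sum of its components in the factors of step $k_ad_a$ if $k_a>1$, and let $e'':=0$ if $k_a=1$. Set
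$$
\phi_a(e):=(e')^{k_a}+e''\in\End(N_a),\qquad\Phi(\omega):=\sum_{a\in A}\langle y_{a'},\phi_a(e)x_a\rangle.
$$
Then $\Phi$ is a $G_0$-invariant polynomial on $U$ with $\Phi(0)=0$. By \ref{D1}, the operator $\phi_a(e)$ raises eigenvalues of $t_0$ by $i(s_a+s_{a'})$, so $\phi_a(e)x_a$ lies in the eigenspace dual to the one in which $y_{a'}$ varies. Hence at a critical point of $\Phi$,
\begin{align}\label{critical}
\phi_a(e)x_a=0\quad\text{ and }\quad\phi_a(e)^{\mathsf T}y_a=0\quad\text{ for all }a\in A.
\end{align}

\begin{lem}\label{lem_factor}
Every $f\in E$ can be written as $f=\Delta_0F$, where $F$ vanishes in $H_T^*(\{\Phi\neq0\})$.
\end{lem}

\begin{proof}
Let $\cJ$ be the kernel of $H_T^*(\mathrm{pt})\to H_T^*(\{\Phi\neq0\})$. Suppose that $X_\lambda=\emptyset$, so that $U=U^{\lambda>0}\oplus U^{\lambda<0}$. Since $\Phi$ is $T$-invariant with no constant term, it vanishes on $U^{\lambda<0}$. Thus the projection to $U^{\lambda>0}$ is nowhere zero on $\{\Phi\neq0\}$, and $P_\lambda\in\cJ$ by \eqref{local_P}.

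For generic $u$, the rational functions in Corollary~\ref{cor_kernel}(ii) are regular at $t_0-u$, so $K_X(\cdot,u)$ lies in the localization of $\cJ$ at $t_0$. As $\cJ$ is homogeneous in $t-t_0$, we get $K_X(\cdot,u)\in\cJ$ for generic $u$, and hence for all $u$. Therefore $E\subseteq\cJ$.

By \eqref{invariant_generators}, we can write $f=\sum_lg_lF_l$ with $F_l\in\cJ$ invariant under $W_0$. Antisymmetrizing over $W_0$ does not change $f$, and makes each $g_l$ divisible by $\Delta_0$.
\end{proof}

\subsection{Critical points are unstable}
Fix a $G_0^c$-invariant Hermitian inner product on $U$. Let $\mu$ be the moment map, so that $\mu(\omega)$ is the linear form $\xi\mapsto\langle\xi\omega,\omega\rangle$ on $i\operatorname{Lie}(G_0^c)$.

\begin{lem}\label{lem_unstable}
If $\omega$ is a critical point of $\Phi$, then $\mu(\omega)\neq\eta$.
\end{lem}

\begin{proof}
Apply the graded Jacobson--Morozov theorem to the component of $e$ in each simple factor. Let $h$ be the sum of the resulting neutral elements, each multiplied by half the step of its factor. Then $h\in\operatorname{Lie}(G_0)\cap[\fg,\fg]$ is semisimple with real eigenvalues in every representation of $G$, so some $g\in G_0$ conjugates it into $\ft_\R$. In the next paragraph we replace $\omega$ and the triples by their images under $g$.

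Set $\lambda:=h-\Im t_0\in\ft_\R$. Both $h$ and $\Im t_0$ act on each component of $e$ by its step, so $\lambda$ annihilates $e$. By \ref{D2}, the element $h$ acts on $N_a$ and $N_a^*$ as $\frac{d_a}2(h'+k_ah'')$, where $h'$ and $h''$ are the neutral elements for $e'$ and $e''$. The element $\Im t_0$ acts on $x_a$ and $y_a$ by $-s_a$. So by \eqref{critical} and Lemma~\ref{lem_sl2}, every eigenvalue of $\lambda$ occurring in $x_a$ or $y_a$ is at least
$$
\frac{d_a(1-k_a)}2+s_a=\frac{d_a+s_a-s_{a'}}2,
$$
which is positive by \ref{D1}. Also $\theta(\lambda)=-\theta(\Im t_0)\le0$. Subtract from $\lambda$ a small positive multiple of the central vector dual to $\theta$. Then $\theta(\lambda)<0$, and all eigenvalues of $\lambda$ occurring in $\omega$ are still nonnegative.

Return to the original $\omega$. By \eqref{ray_property}, there is a ray $\rho$ with $\theta(\rho)<0$ and $g\omega\in U^{\rho\ge0}$. The subspace $U^{\rho\ge0}$ is stable under a parabolic subgroup $Q$ of $G_0$, and $G_0=QG_0^c$, so we may take $g\in G_0^c$. For $\xi:=\operatorname{Ad}(g^{-1})\rho$, we get $\mu(\omega)(\xi)=\mu(g\omega)(\rho)\ge0$. On the other hand, $\eta(\xi)\le\theta(\rho)+|\eta-\theta|\,|\rho|<0$ by \eqref{eta}.
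\end{proof}

\subsection{Proof of Theorem~\ref{thm_vanishing}}
Let $Z:=\{\omega\in U:\mu(\omega)|_{\ft_\R}=\eta\}$, and let $Z_0\subseteq Z$ be as in Theorem~\ref{thm_toric}. Write $f=\Delta_0F$ as in Lemma~\ref{lem_factor}. We claim that $f$ vanishes in $H^*_{T^c}(Z)$.

Consider the $T^c$-stable open sets
$$
Z_1:=\{\omega\in Z:\mu(\omega)\neq\eta\}\qquad\text{and}\qquad Z_2:=\{\omega\in Z:\Phi(\omega)\neq0\}.
$$
On $Z_1$, the map $\mu-\eta$ is nowhere zero. It takes values in the annihilator of $\ft_\R$, which is isomorphic to the complex representation of $T^c$ with weights $R_0\cap R_+$. So $\Delta_0$ vanishes in $H^*_{T^c}(Z_1)$. Since $F$ vanishes in $H^*_{T^c}(Z_2)$, the cup product $f$ vanishes in $H^*_{T^c}(Z_1\cup Z_2)$.

Now run the gradient flow of $\Re\Phi|_Z$ on the compact set $Z_0$ for a short positive time. This flow is $T^c$-equivariant. Since $\Phi=0$ on $Z_0$, every noncritical point of $Z_0$ moves into $Z_2$. At a critical point $\omega$ of $\Re\Phi|_Z$, the differential of $\Re\Phi$ also vanishes on $\ft_\R\cdot\omega$, by $T$-invariance. Hence $\omega$ is a critical point of $\Phi$ on $U$, and $\omega\in Z_1$ by Lemma~\ref{lem_unstable}. So the inclusion $Z_0\to Z$ is equivariantly homotopic to a map into $Z_1\cup Z_2$. Therefore $f$ vanishes on $Z_0$, and the claim follows from Theorem~\ref{thm_toric}(ii).

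By Theorem~\ref{thm_toric}(i), it remains to check that each product $\prod_{j\in L}u_j$ appearing there lies in the localization of $I$. Since $\eta$ is not in the cone of the weights outside $L$, there is a vector in $\ft_\R$ at which $\eta$ is positive and all those weights are nonpositive. By \eqref{ray_property} we may take this vector to be a ray $\rho$. Then $P_\rho\in I$, and by \eqref{local_P} it divides $\prod_{j\in L}u_j$ in the local ring at $t_0$.\hfill\qed

\section{Positive semidefiniteness}\label{sec_positive}

\noindent Call a Bethe datum \defn{polarized} if there is a $W$-invariant vector $\zeta\in\ft_\R$ acting as the identity on every $N_a$. The data attached to the vertices of our periodic arrangement in Section~\ref{sec_vectors} will always be polarized, even when $G$ is semisimple.

\begin{thm}\label{thm_positive}
For every polarized Bethe datum, $K_X^\alt$ is positive semidefinite.
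\end{thm}

\begin{proof}
We use induction on the rank of $X$. In rank $0$ we have $K_X^\alt=1$. In positive rank, the identity component of the common kernel of the characters $v_j$ is a central torus which acts trivially on every $N_a$. After dividing by it, we may assume that $X$ spans. If every $N_a$ is zero, then $K_X$ has degree less than $|R_+|$ in $t$, so $K_X^\alt=0$. Otherwise $\zeta\neq0$, and so there is a nonzero $W$-invariant form $\theta\in\ft_\R^*$. Let $\eta$ and $I$ be as in Section~\ref{sec_vanishing}.

For each ray $\rho$, the list $X_\rho$ belongs to the polarized datum formed by the centralizer of $\rho$ and the subspaces of the $N_a$ annihilated by $\rho$. The polynomial $P_\rho$ is invariant under the Weyl group of this centralizer. So in antisymmetrizing $[P_\rho]K_{X_\rho}$ over $W$, we may first replace $K_{X_\rho}$ by $K^\alt_{X_\rho}$, which is positive semidefinite by induction. The result is a sum of terms $[\Alt(P_\rho g)]$ with $g\in\C[\ft]$.

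If $\theta(\rho)>0$, then $P_{w\rho}\in I$ for all $w\in W$, so $\Alt(P_\rho g)\in I$. If $\theta(\rho)<0$, then likewise $\Alt(P_\rho g)^*\in I$, because $P_\rho^*=\pm P_{-\rho}$. Applying $\theta$ to \eqref{flux} and antisymmetrizing, we therefore obtain
\begin{align}\label{in_out}
-i\big(\theta(t)-\theta(u)\big)K_X^\alt=\sum_l[g_l]-\sum_l[\tilde g_l],\quad\text{ where }g_l\in I\text{ and }\tilde g_l^{\,*}\in I.
\end{align}

Since $K^\alt_X$ is a real combination of terms $[f]$, we can diagonalize it:
$$
K_X^\alt=\sum_{m=1}^n\epsilon_m[f_m],\quad\text{ where $\epsilon_m=\pm1$ and $(f_1,\dots,f_n)$ is a basis of $E$.}
$$
We must show that $\Sigma:=\operatorname{diag}(\epsilon_1,\dots,\epsilon_n)$ is positive semidefinite. The $f_m$ and the $f_m^*$ lie in $\cP$, so each of the two families is linearly independent modulo $I$, by Lemma~\ref{lem_complement}.

The right-hand side of \eqref{in_out} vanishes when we reduce modulo $I$ in both variables. Applying functionals in $u$ which vanish on $I$ and are dual to the $f_m^*$, we find a matrix $D$ such that
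$$
\theta f_m\equiv\sum_{m'}D_{m,m'}f_{m'}\pmod I.
$$
The eigenvalues of $D$ are those of multiplication by $\theta$ on the image of $E$ in $\C[\ft]/I$. Each of them equals $\theta(t_0)$ for some point $t_0$ at which this image has nonzero localization. By Theorem~\ref{thm_vanishing}, they all have negative imaginary part.

Given $x\in\C^n$, choose a functional $\varphi$ on $\C[\ft]$ which vanishes on $I$ and has $\varphi(f_m)=x_m$. Apply $\varphi$ to \eqref{in_out} in the variable $t$, and $g\mapsto\overline{\varphi(g^*)}$ in the variable $u$. This gives
$$
x^\dagger\big(iD^\dagger\Sigma-i\Sigma D\big)x=-\sum_l|\varphi(\tilde g_l)|^2\le0.
$$
Hence $x(\tau)^\dagger\Sigma x(\tau)$ is weakly decreasing along the trajectory $x(\tau):=e^{-i\tau D}x$. By the location of the eigenvalues of $D$, we have $x(\tau)\to0$ as $\tau\to+\infty$. Therefore $x^\dagger\Sigma x\ge0$.
\end{proof}

\section{Bethe vectors}\label{sec_vectors}

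\noindent We now prove Theorems~\ref{thm_main}, \ref{thm_vectors}, and~\ref{thm_half} for an arbitrary Bethe datum, with $S_q$ as the set of solutions. If $X$ does not span, then there are no isolated solutions and $\cN=0$, so we may take $\psi=0$. We assume from now on that $X$ spans and $r\ge1$.

\subsection{A periodic arrangement}
Fix an irrational number $\varepsilon$. Set $\varepsilon_j:=\varepsilon$ if $j\in X$ comes from one of the $N_a$, and $\varepsilon_j:=0$ if $j$ comes from a root. Consider the $\Lambda$-periodic arrangement in $\ft_\R$ formed by the hyperplanes $v_j\in\varepsilon_j+\Z$. All of its edges are bounded. Let $\Xi$ be a set of representatives for its finitely many $\Lambda$-orbits of vertices. For any $\xi\in\ft_\R$, define
$$
X_\xi:=\{j\in X:v_j(\xi)\in\varepsilon_j+\Z\},\qquad\Psi_\xi:=\frac{\prod_{j\in X}b_j^{\lceil v_j(\xi)-\varepsilon_j\rceil}}{\prod_{j\in X_\xi}(\ell_j-is_j)},\qquad\kappa_\xi:=[\Psi_\xi]\,K_{X_\xi}.
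$$
These depend only on the open face $F$ containing $\xi$, so we may write $\kappa_F$. For $\lambda\in\Lambda$ we have
\begin{align}\label{quasiperiodic}
\Psi_{\xi+\lambda}=B^\lambda\Psi_\xi\qquad\text{and}\qquad\kappa_{\xi+\lambda}(t,u)=\frac{B^\lambda(t)}{B^\lambda(u)}\,\kappa_\xi(t,u).
\end{align}
The edges $F$ leaving a vertex $\xi$ correspond to the rays $\rho_F$ of $X_\xi$. On such an edge the list is $(X_\xi)_{\rho_F}$, and $\Psi_F=\pm P_{\rho_F}^{X_\xi}\Psi_\xi$. So \eqref{flux} becomes
\begin{align}\label{vertex_flux}
\kappa_\xi\cdot\delta=\sum_{F\text{ leaving }\xi}\kappa_F\cdot\rho_F.
\end{align}

\begin{lem}\label{lem_abelian}
Let $\kappa:=\sum_{\xi\in\Xi}\kappa_\xi$. Then $\kappa(t,t)=\det H(t)$, and $\kappa\cdot\delta=0$ on the scheme $S_q\times S_q$ for every twist $q$.
\end{lem}

\begin{proof}
On the diagonal, $[b_j]=1$ and $[p_j^\pm]=\ell_j^2+s_j^2$. Each basis $J$ of $X$ is contained in $X_\xi$ for exactly $\vol(J)$ vertices $\xi\in\Xi$. Hence
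$$
\kappa(t,t)=\sum_{J\text{ basis of }X}\vol(J)^2\prod_{j\in J}\frac{2s_j}{\ell_j(t)^2+s_j^2},
$$
which is $\det H(t)$ by \eqref{general_H} and the Cauchy--Binet formula.

On $S_q\times S_q$, the functions $\kappa_F$ are $\Lambda$-periodic by \eqref{quasiperiodic}. When we sum \eqref{vertex_flux} over $\xi\in\Xi$, each orbit of edges occurs once with each orientation, so the sum is zero.
\end{proof}

\subsection{Symmetrization}
Let $S\subseteq\ft^\circ$ be the subscheme defined by $B^{\alpha^\vee}=1$ for all coroots $\alpha^\vee$. It contains every $S_q$, and it is stable under $W$ and under conjugation. Set
$$
\gamma:=\prod_{\alpha\in R_+}\frac{\alpha+id_\alpha}{\alpha},\qquad\widehat\kappa_\xi(t,u):=\frac1{|W|}\sum_{w,w'\in W}\big([\gamma]\kappa_\xi\big)(wt,w'u).
$$

\begin{prop}\label{prop_squares}
For every $\xi\in\ft_\R$, there are finitely many $W$-invariant regular functions $\psi_{\xi,m}$ on $\ft^\circ$ such that $\widehat\kappa_\xi=\sum_m[\psi_{\xi,m}]$ on the scheme $S\times S$.
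\end{prop}

\begin{proof}
Let $G_\xi$ be the identity component of the centralizer of $\exp(2\pi i\xi)\in T$. Its roots are $R_\xi=\{\alpha:\alpha(\xi)\in\Z\}$; let $W_\xi$ be its Weyl group. The eigenspaces of $\exp(2\pi i\xi)$ in the $N_a$ with eigenvalue $e^{2\pi i\varepsilon}$ form a Bethe datum for $G_\xi$, whose list is $X_\xi$.

This datum is polarized. Indeed, choose a $\Q$-linear map $\R\to\Q$ sending $1\mapsto0$ and $\varepsilon\mapsto1$, and apply it to the coordinates of $\xi$ in a basis of $\Lambda$. On the resulting vector $\zeta$, the roots in $R_\xi$ vanish and the weights of the datum equal $1$. By Theorem~\ref{thm_positive}, the $W_\xi$-antisymmetrization of $K_{X_\xi}$ has the form $\sum_m[f_m]$.

We claim that $\gamma\Psi_\xi$ is $W_\xi$-antisymmetric on $S$. Let $\Theta_\xi:=\gamma\Psi_\xi\prod_{\alpha\in R_\xi\cap R_+}\alpha$. With $x:=\alpha(\xi)$ and $y:=\alpha(t)$, the factor of $\Theta_\xi(t)$ coming from $\alpha\in R_+$ is
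$$
\Big(\frac{y-id_\alpha}{y+id_\alpha}\Big)^{x}\ \text{ if }x\in\Z,\qquad\text{and}\qquad\frac{y+id_\alpha}{y}\Big(\frac{y-id_\alpha}{y+id_\alpha}\Big)^{\lceil x\rceil}\ \text{ if }x\notin\Z.
$$
Both expressions are unchanged under $(x,y)\mapsto(-x,-y)$. Since $W$ permutes the weights of each $N_a$, it follows that $\Theta_{w\xi}(wt)=\Theta_\xi(t)$ for all $w\in W$. If $w$ is the reflection in a root $\alpha\in R_\xi$, then $w\xi=\xi-\alpha(\xi)\alpha^\vee$, and so \eqref{quasiperiodic} gives
$$
\Theta_\xi(wt)=\Theta_{w\xi}(t)=B^{-\alpha(\xi)\alpha^\vee}(t)\,\Theta_\xi(t).
$$
Thus $\Theta_\xi$ is $W_\xi$-invariant on $S$, which proves the claim.

By the claim, on $S\times S$ we may replace $K_{X_\xi}$ by its $W_\xi$-antisymmetrization in the definition of $\widehat\kappa_\xi$. So we can take
\begin{gather}\label{defn_psi}
\psi_{\xi,m}(t):=|W|^{-1/2}\sum_{w\in W}(\gamma\Psi_\xi f_m)(wt).\qedhere
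\end{gather}
\end{proof}

We define the \defn{Bethe vector} $\psi(t)$ to have coordinates $\psi_{\xi,m}(t)$, over all $\xi\in\Xi$ and all $m$, in a coordinate space $\mathcal H$ with the standard Hermitian inner product.

\begin{example}
In Examples~\ref{eg_intro} and~\ref{eg_kernel}, we can take $\Xi=\{(\varepsilon,\varepsilon)\}$, and \eqref{defn_psi} gives
$$
\psi(t)=\frac{\sqrt{2k(k-1)}}{(t_1-\frac{ik}2)(t_2-\frac{ik}2)}.
$$
At the solution $(\tau,-\tau)$ the denominator is $-k(k-1)/4$. Hence $|\psi(t)|^2=32/(k(k-1))$, which agrees with the value of $\cN(t)$ found earlier.
\end{example}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm_vectors}]
Let $q$ be a twist. By Proposition~\ref{prop_squares}, on $S_q\times S_q$ we have
\begin{align}\label{two_ways}
\cK(t,u):=\sum_{\xi\in\Xi}\sum_m\psi_{\xi,m}(t)\psi^*_{\xi,m}(u)=\frac1{|W|}\sum_{w,w'\in W}\big([\gamma]\kappa\big)(wt,w'u).
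\end{align}
By Lemma~\ref{lem_abelian}, the term indexed by $(w,w')$ is annihilated by the coordinates of $wt-w'u$. Hence $\cK(t,u)=0$ if $u\notin Wt$. Since $W$ acts freely on $\ft^\circ$, only the terms with $w=w'$ survive near a point $(t_0,t_0)$ of $S_q\times S_q$. So near this point $\cK$ is annihilated by the coordinates of $t-u$, and its restriction to the diagonal is the $W$-invariant function $\gamma\gamma^*\det H=\cN$.

If $q$ is unitary and $t,t'\in S_q$, then $\bar t'\in S_q$ and $\langle\psi(t),\psi(t')\rangle=\cK(t,\bar t')$. As $\cK$ is $W$-invariant in each variable, this proves part (ii).

For part (i), let $t_0$ be an isolated point of $S_q$ with local algebra $\cO$, and regard $\cK$ as an element of $\cO\otimes\cO$. If $\psi(t_0)=0$, then $(\mathrm{ev}\otimes1)\cK=0$ by \eqref{two_ways}, so $\cN=0$ in $\cO$ by Lemma~\ref{lem_socle}. But $\cN$ is a unit times the Jacobian determinant of the $r$ equations $B^\lambda=q(\lambda)$, for $\lambda$ in a basis of $\Lambda$. This determinant is nonzero in $\cO$, a contradiction.
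\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
By Theorem~\ref{thm_vectors}(i), we have $\langle\psi(t),\psi(t)\rangle>0$. By Theorem~\ref{thm_vectors}(ii) with $t'=t$, this forces $\bar t\in Wt$ and $\cN(t)>0$. In particular $\det H(t)\neq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_half}]
For a face $F$ of the periodic arrangement, let $c_F:=\widehat\kappa_F(t,\bar t)$. Then $c_F\ge0$ by Proposition~\ref{prop_squares}, and $c_{F+\lambda}=e^{2\theta(\lambda)}c_F$ by \eqref{quasiperiodic}. Since $\theta$ is $W$-invariant, $\theta(\delta)=2\theta(\Im t)$ at every point $(wt,w'\bar t)$. So \eqref{vertex_flux} gives
$$
2\theta(\Im t)\,c_\xi=\sum_{F\text{ leaving }\xi}\theta(\rho_F)\,c_F
$$
for every vertex $\xi$. Multiply by $e^{-2\theta(\xi)}$ and sum over $\Xi$ to get
$$
2\theta(\Im t)\sum_{\xi\in\Xi}e^{-2\theta(\xi)}c_\xi=\sum_F\theta(\rho_F)\big(e^{-2\theta(\xi_F)}-e^{-2\theta(\xi_F')}\big)c_F.
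$$
Here $F$ runs over representatives of the orbits of edges, each oriented in one way, from $\xi_F$ to $\xi'_F$. Every term on the right is nonnegative, since $\xi_F'-\xi_F$ is a positive multiple of $\rho_F$. The sum on the left is positive by Theorem~\ref{thm_vectors}(i).
\end{proof}

\section{Special cases}\label{sec_examples}

\noindent We conclude by writing out three families of equations covered by Theorem~\ref{thm_main}, and by showing that its hypotheses are needed. In each family, a solution is understood to lie in $\ft^\circ$.

\begin{example}[Simple Lie algebras]
Let $\beta_1,\dots,\beta_n$ be the simple roots of a simple Lie algebra, and set $d_p:=(\beta_p,\beta_p)/2$. Its XXX Bethe equations \cite{OW}, in unknowns $t_{p,j}$ for $1\le p\le n$ and $1\le j\le n_p$, are
$$
\prod_{a\in A_p}\frac{t_{p,j}+m_a+\frac i2k_ad_p}{t_{p,j}+m_a-\frac i2k_ad_p}=q_p\prod_{(p',l)\neq(p,j)}\frac{t_{p,j}-t_{p',l}+\frac i2(\beta_p,\beta_{p'})}{t_{p,j}-t_{p',l}-\frac i2(\beta_p,\beta_{p'})}.
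$$
Suppose that $|q_p|=1$, and that the multiset $\{(k_a,m_a):a\in A_p\}$ is stable under conjugation with $|\Im m_a|<d_p/2$. Take $G=\prod_p\GL_{n_p}$ with steps $d_p$, and take $N_a=\C^{n_p}$ for $a\in A_p$, regrouped as in Section~\ref{sec_data}. For each edge $\{p,p'\}$ of the Dynkin diagram, add $\Hom(\C^{n_p},\C^{n_{p'}})$ as a fixed point of the involution, with $z=0$, $d=\min(d_p,d_{p'})$, and $2s=\max(d_p,d_{p'})$. This is a Bethe datum. So every isolated solution is simple, and each set $\{t_{p,1},\dots,t_{p,n_p}\}$ is stable under conjugation. In type $A$ with $k_a=1$ and all masses attached to an end node, these are the equations behind Theorem~\ref{thm_MTV}.
\end{example}

\begin{example}[Quivers with loops]
Let $G=\GL_n$, take copies of $\C^n$ with real masses $m_a$ and the adjoint representation with real mass $z$, and let all $k_a=1$. With $(\epsilon_1,\epsilon_2,\epsilon_3):=(z+\frac i2,-z+\frac i2,-i)$, the equations \eqref{bethe} become
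$$
\prod_a\frac{t_j+m_a+\frac i2}{t_j+m_a-\frac i2}\ \prod_{l\neq j}\prod_{c=1}^3\frac{t_j-t_l+\epsilon_c}{t_j-t_l-\epsilon_c}=q.
$$
These are the Bethe equations of the instanton moduli spaces. For $|q|=1$, their isolated solutions are simple and self-conjugate. The same holds for every quiver, with arbitrary real masses on the arrows.
\end{example}

The two families above are attached to Yangians (see \cite{MO} for quivers). We know of no integrable model for the next one when $n\ge3$.

\begin{example}[Binary forms]
Let $G=\SL_2$, and take the single triple $(\Sym^n\C^2,1,m)$ with $n\ge2$ and $m\in\R$. The Bethe equation is
$$
\prod_{l=n,\,n-2,\,\dots,\,-n}\left(\frac{lt+m+\frac i2}{lt+m-\frac i2}\right)^l=\left(\frac{2t+i}{2t-i}\right)^2.
$$
It does not hold identically, so all solutions are isolated. Hence each is simple, and is either real or purely imaginary. For $n=2$ the equation reduces to $4t^2=m^2-\frac34$, so both possibilities occur.
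\end{example}

\begin{example}[Sharpness]\label{eg_sharp}
Let $G=\GL_1$, take the triples $(\C,1,\pm iy)$ with the standard character, and let $q=-1$. The equation is $t^2=\frac14-y^2$, whose solutions are not real when $y>\frac12$. So the strip in \eqref{strip} cannot be widened.

Let $G=\GL_2$, take the single triple $(\C^2,1,0)$, and let $q=1$. Then every point $(\tau,-\tau)\in\ft^\circ$ is a solution, and it is not self-conjugate unless $\tau^2$ is real. So the restriction to isolated solutions cannot be removed.
\end{example}

\end{document}
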